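# Partially Dynamic Shortest Paths in Undirected Graphs with Polylogarithmic Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain $(1+\varepsilon)$-approximate single-source distances in a weighted undirected graph in total time $m\,\mathrm{polylog}(m)\log(nW)/\varepsilon^3$, under either edge insertions or edge deletions. The algorithms are online and use no predictions. The insertion algorithm is deterministic. The deletion algorithm is Las Vegas and works against an adaptive adversary. The best previous online bounds for sparse graphs were $m^{1+o(1)}$. We also give the first decremental all-pairs distance oracle with polylogarithmic stretch and polylogarithmic amortized update time.

## 1. Introduction

Let $G$ have $n\ge2$ vertices, edge lengths in $[1,W]$, and a source $s$. Edges are either only inserted or only deleted, and $m\ge n$ bounds the number of edges ever present. The goal is to maintain, for every vertex $v$, an explicit estimate between $\mathrm{dist}(s,v)$ and $(1+\varepsilon)\,\mathrm{dist}(s,v)$. Throughout, $0<\varepsilon\le1$ and $\tilde O$ hides powers of $\log m$.

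McCauley, Moseley, Niaparast, Niaparast and Singh [MMN+25] solve this problem in time $\tilde O(m\log(nW)/\varepsilon)$ when the updates are known in advance (see also [GK25]). Given a predicted sequence with error $\eta$, they lose a factor $\eta$. The underlying question is whether near-linear time requires any knowledge of the future. We show that in undirected graphs it does not.

### Previous work

Even and Shiloach [ES81] gave an exact $O(mn)$ algorithm for unweighted graphs. For constant $\varepsilon$ and polynomial $W$, the best online bounds were as follows.

- **Undirected graphs.** Henzinger, Krinninger and Nanongkai [HKN18] obtained $m^{1+o(1)}$ for deletions, and Łącki and Nazari [LN22] improved the overhead to $2^{\tilde O(\sqrt{\log n})}$. Both assume an oblivious adversary. Bernstein, Probst Gutenberg and Saranurak [BGS21] obtained $m^{1+o(1)}$ deterministically.
- **Directed graphs.** Liu [Liu25] obtained $m^{1+o(1)}$ for insertions. Cui, Li, Miao and Wang [CLMW26] obtained $m^{1+o(1)}/\varepsilon$ for both insertions and deletions. These algorithms are deterministic.
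- **Polylogarithmic update time.** This was known for very dense graphs [BC16]. For sparse graphs it was known only under insertions and with polylogarithmic stretch, through the all-pairs oracle of Forster, Nazari and Probst Gutenberg [FNP23]. Known decremental all-pairs oracles for sparse graphs have superpolylogarithmic overhead [Che18, Chu21, BGS21, LN22].

Removing this "$n^{o(1)}$-bottleneck" is highlighted as an open problem in [FNP23].

### Results

All graphs below are undirected. An *adaptive adversary* chooses each update after seeing all earlier outputs.

**Theorem 1.** Under edge insertions, a deterministic algorithm maintains $(1+\varepsilon)$-approximate distances from $s$ in total time $\tilde O(m\log(nW)/\varepsilon^3)$.

**Theorem 2.** Under edge deletions, a randomized algorithm maintains $(1+\varepsilon)$-approximate distances from $s$ in total time $\tilde O(m\log(nW)/\varepsilon^3)$. The estimates are always correct. The time bound holds in expectation and with high probability against an adaptive adversary.

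**Theorem 3.** Under edge deletions, one can maintain an all-pairs distance oracle with stretch $O(\log^5m)$, total update time $\tilde O(m\log(nW))$, and query time $\tilde O(\log(nW))$. The probabilistic guarantees are those of Theorem 2.

The directed case, which [MMN+25] covers when predictions are good, remains open. Our dependence on $\varepsilon$ is worse than that of [CLMW26], and our logarithmic exponents are large. The theorems concern distances, not path reporting. We count operations on reals, including $\exp$, $\log$, rounding and sampling, at unit cost.

### Ideas and credit

Both algorithms run local search on one convex potential whose total decrease is near-linear. This accounting comes from dynamic interior point methods [CKL+24, BCK+24]. Auxiliary source edges appear in [Liu25], and degree-weighted demands that certify all targets at once appear in [CLMW26]. Those papers find improving steps with fully dynamic data structures, which cause the $m^{o(1)}$ overhead. We replace those structures by explicit lists of steps.

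For deletions, the steps come from a hierarchy of partitions of unity, and distances at each scale are used to build the next scale. This adapts the static methods of Sherman [She17] and Rozhoň et al. [RGH+22], with ball carving as in Bartal [Bar96]. The main point is that neither the quality of a level nor its number of changes depends on the levels below it, so losses do not compound. Adaptivity is handled by hidden samples at all densities and a transcript count in the spirit of [DFH+15].

For insertions, the steps push flow around cycles, as in [KOSZ13], and each cycle has at most three edges. We build the cycles from the vertex sparsifiers of [ASZ20, FNP23]. Kyng et al. [KMPS26] use a related dichotomy between local and projected cycles.

The proofs below are self-contained.

## 2. Reduction to a bounded problem

Put $L=\lceil\log_2m\rceil$. We may assume $\varepsilon\ge1/m$, since otherwise we can rerun Dijkstra's algorithm after every update.

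In the *bounded problem*, lengths lie in $[1,R]$, and $R$ and $1/\delta\ge2$ are polynomial in $m$. We must maintain $\min\{R,\mathrm{dist}(s,v)\}$ within additive error $\delta R$. It suffices to solve this problem in time $\tilde O(m/\delta^3)$, as follows.

For each power of two $D\in[1,2nW]$, put $u=\varepsilon D/(8n)$, $R=24n/\varepsilon$ and $\delta=\varepsilon/24$. Form $G_D$ by replacing each length $\ell$ with $\max\{1,\ell/u\}$ and discarding edges longer than $R$. The rounding adds at most $n$ to a simple path, and $\delta R=n$. Multiplying the estimate in $G_D$ by $u$ therefore gives a number $x_D$ with
$$|x_D-\min\{3D,\mathrm{dist}(s,v)\}|\le\varepsilon D/4 .$$
So $x_D-\varepsilon D/4$ is always a lower bound on the distance, and $x_D+\varepsilon D/4$ is an upper bound whenever it is below $3D$. If $D\le\mathrm{dist}(s,v)<2D$, both bounds are valid and within $\varepsilon D/2$ of the distance.

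Under insertions, output the least upper bound seen so far. Under deletions, output the greatest lower bound seen so far divided by $1-\varepsilon/2$, or $\infty$ once that bound exceeds $nW$. For $s$, output $0$.

## 3. Deletions: distances from a hierarchy

Let $H$ be a graph with lengths at least $1$, and let $k,\kappa\ge1$ and $\Lambda\ge2$. A *$(k,\Lambda,\kappa)$-hierarchy* has levels $i=0,1,\dots$. Level $i$ gives each vertex $v$ a probability vector $\pi_i(v)=(\pi_C(v))_C$, indexed by the *clusters* of that level. We write $v\in C$ if $\pi_C(v)>0$. Level $0$ has one singleton cluster for each vertex. We require:

- **(H1)** Each vertex is in at most $k$ clusters of each level.
- **(H2)** Every edge $uv$ satisfies $\|\pi_i(u)-\pi_i(v)\|_1\le\Lambda\,\ell_{uv}/2^i$.
- **(H3)** Vertices in the same level-$i$ cluster are within distance $\kappa2^i$ in $H$.

**Proposition 4.** Let $H$ undergo batches of vertex deletions, edge deletions and length increases, with $M=|V(H)|+2|E(H)|\le3m$ initially. Fix a source set $S$, from which deleted vertices are dropped. Let $R\ge1$ and $1/\delta\ge2$ be polynomial in $m$.

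Suppose that initially and after each batch we are given a hierarchy of the current graph on all levels with $2^i\le\delta R$, with $k,\Lambda,\kappa=\tilde O(1)$. Let $U$ be the total number of changes to the graph and to the vectors $\pi_i(v)$.

Then a deterministic algorithm maintains numbers $y_v$ within $\delta R$ of $d(v)=\min\{R,\mathrm{dist}_H(S,v)\}$ in total time $\tilde O(M/\delta^3+U)$.

### The algorithm

Ignore edges longer than $R$. Choose $\lambda=\Theta(L/\delta)$ large enough that $\Phi_0:=(\lambda+2)M$ satisfies
$$\ln(10R\Phi_0)\le\delta\lambda/8, \tag{1}$$
and put $\mu=R/\lambda$.

Let $b_v$ be one plus the initial degree of $v$. Let $c_v=0$ for $v\in S$ and $c_v=R$ otherwise. View each edge as two opposite arcs, and define
$$a_v=b_v\,e^{(y_v-c_v)/\mu},\qquad w_{uv}=\exp\Big(\lambda\Big(\frac{y_v-y_u}{\ell_{uv}}-1\Big)\Big),$$
$$\Phi(y)=\sum_v\Big(a_v+b_v\frac{R-y_v}{\mu}\Big)+\sum_{\text{arcs }uv}w_{uv}.$$
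Write $g=\nabla\Phi(y)$ and $\omega_v=b_v+a_v+\sum_u(w_{uv}+w_{vu})$.

Let $h$ be the largest nonnegative integer with $\kappa2^h\le\mu/10$, or $0$ if there is none. Levels $0,\dots,h$ are available, and $\kappa2^h>\mu/20$. The *tests* are the following functions on the vertices:

- at level $i<h$, the nonzero products $\phi=\pi_A\pi_B$, where $A$ has level $i$ and $B$ has level $i+1$;
- at level $h$, the nonzero functions $\phi=\pi_B$, where $B$ has level $h$.

Each vertex lies in the support of at most $q=(h+1)k^2$ tests. Put
$$\omega(\phi)=\sum_{v\in\mathrm{supp}\,\phi}\omega_v,\qquad \tau=\frac1{320\kappa q},\qquad\gamma=\frac{\tau}{8\Lambda^2\lambda^2}.$$

Start from $y=0$. Initially and after each batch, while some test $\phi$, of level $i$, has $2^i|\langle g,\phi\rangle|>\tau\,\omega(\phi)$, take the step
$$y\leftarrow y-\mathrm{sign}(\langle g,\phi\rangle)\,\gamma2^i\phi .$$

### Running time

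Initially $\Phi\le\Phi_0$. With $x=(y_v-c_v)/\mu$, the term of vertex $v$ is at least $e^x-x\ge e^x/2$. So every term of $\Phi$ is positive, and deletions do not increase $\Phi$. Neither do length increases, because
$$w_{uv}+w_{vu}=2e^{-\lambda}\cosh\big(\lambda(y_v-y_u)/\ell_{uv}\big).$$
Changes to the hierarchy do not affect $\Phi$ at all.

By (H2), a level-$i$ test has $|\phi(u)-\phi(v)|\le2\Lambda\ell_{uv}/2^i$. Also $2^i\le R$. A step therefore changes each exponent in $\Phi$ by at most $2\Lambda\lambda\gamma\le1$, and it changes only exponentials counted in $\omega(\phi)$. Since $e^x\le1+x+x^2$ for $|x|\le1$, the step decreases $\Phi$ by at least
$$\big(\gamma\tau-(2\Lambda\lambda\gamma)^2\big)\,\omega(\phi)=\tfrac12\gamma\tau\,\omega(\phi).$$

Store $g_v$ and $\omega_v$ for each vertex. For each test, store its support, $\langle g,\phi\rangle$ and $\omega(\phi)$, and keep a list of the violated tests. Changing an edge or a vector $\pi_i(v)$ costs $\tilde O(1)$. Changing $y_v$ or deleting $v$ costs $\tilde O(b_v)$.

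Since $b_v\le\omega_v$, a step costs $\tilde O(\omega(\phi))$. All steps together cost $\tilde O(\Phi_0/(\gamma\tau))=\tilde O(M/\delta^3)$.

### The upper bound on $y$

Every term of $\Phi$ is at most $\Phi_0$. By (1), this gives $y_v\le c_v+\delta R/8$ at every vertex and $|y_u-y_v|\le(1+\delta/8)\ell_{uv}$ on every edge. If $d(v)<R$, sum along a shortest path from $S$. Otherwise use $c_v\le R$. In both cases $y_v\le d(v)+\delta R/4$.

### The lower bound on $y$

Suppose no test is violated. Define
$$z_v=(1-\delta/2)\,d(v)-y_v,\qquad \xi_v=e^{z_v/\mu},\qquad \Omega=\sum_v\omega_v\xi_v .$$
On every edge, $|z_u-z_v|\le3\ell_{uv}$. We estimate $\langle g,\xi\rangle$ in two ways.

**First estimate: $\mu\langle g,\xi\rangle+\Omega/4\le5M/4$.** The left side equals
$$\sum_v\Big(\tfrac54a_v\xi_v-\tfrac34b_v\xi_v\Big)+\sum_{\text{arcs }uv}w_{uv}\Big(\frac{R}{\ell_{uv}}(\xi_v-\xi_u)+\frac{\xi_u+\xi_v}{4}\Big).$$
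Since $d(v)\le c_v$, we have $a_v\xi_v\le b_v$. There are two kinds of arcs.

- If $y_v-y_u\ge(1-\delta/4)\ell_{uv}$, then $z_v-z_u\le-\delta\ell_{uv}/4$. As $\delta\lambda\ge4$ and $\ell_{uv}\le R$, this gives $\xi_v\le\xi_ue^{-\ell_{uv}/R}\le\xi_u(1-\ell_{uv}/(2R))$. The arc contributes at most $0$.
- Otherwise $w_{uv}\le e^{-\delta\lambda/4}\le1/(10R)$. As $\ell_{uv}\ge1$, the arc contributes at most $(\xi_u+\xi_v)/8$.

The arcs contribute at most $\frac14\sum_vb_v\xi_v$ in total, which proves the estimate.

**Second estimate: $\mu|\langle g,\xi\rangle|\le\Omega/8$.** For each cluster $A$, let $\xi_A$ be the value of $\xi$ at some vertex of $A$. Each level is a partition of unity, so the following sum telescopes:
$$\xi=\sum_{i<h}\ \sum_{\substack{A\text{ of level }i\\B\text{ of level }i+1}}(\xi_A-\xi_B)\,\pi_A\pi_B+\sum_{B\text{ of level }h}\xi_B\,\pi_B .$$

On a cluster $A$ of level $i\in[1,h]$, (H3) shows that $z$ varies by at most $3\kappa2^i\le0.3\mu$. (The paths involved are shorter than $R$, so they use no ignored edge.) Hence $|\xi_A-\xi_v|\le4\kappa2^i\xi_v/\mu$ for all $v\in A$. This also holds trivially at level $0$. At level $h$ we get $\xi_B\le2\xi_v\le40\kappa2^h\xi_v/\mu$ for $v\in B$.

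So the coefficient of any level-$i$ test has absolute value at most $40\kappa2^i\xi_v/\mu$, for every $v$ in its support. Since no test is violated,
$$\mu|\langle g,\xi\rangle|\le40\kappa\tau\sum_\phi\sum_{v\in\mathrm{supp}\,\phi}\omega_v\xi_v\le40\kappa\tau q\,\Omega=\Omega/8 .$$

The two estimates give $\Omega\le10M$. Since $\omega_v\ge1$, every vertex has $z_v\le\mu\ln(10M)\le\delta R/8$. Thus $y_v\ge d(v)-\delta R$, which proves Proposition 4. ∎

## 4. Deletions: maintaining the hierarchy

We use Proposition 4 inside each cluster to detect when the cluster must be cut. The lower levels need not satisfy (H3) in the induced subgraph, because their short paths may leave it. We repair this by stretching lengths near the boundary.

For $p:V\to[0,1]$, let $G_p$ be the graph induced on $\{p>0\}$, with lengths $\ell_{uv}/\min\{p(u),p(v)\}$.

**Lemma 5.** Suppose levels $0,\dots,i-1$ form a $(k,\Lambda,\kappa)$-hierarchy of $G$. Let $r=2^i$, and suppose $|p(u)-p(v)|\le\Lambda\ell_{uv}/r$ on every edge. Then $G_p$ has a $(2k,5\Lambda,4\kappa)$-hierarchy on all levels $j$ with $2^j\le r/(4\kappa\Lambda)$. Each of its vectors at $v$ is computed in $\tilde O(k)$ time from $p(v)$ and the given vectors at $v$.

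*Proof.* Extend the given hierarchy to negative levels by singletons, and give clusters of different levels different names. For real $x$, define $\Pi_x(v)$ by linear interpolation between $\pi_{\lfloor x\rfloor}(v)$ and $\pi_{\lfloor x\rfloor+1}(v)$. Then
$$\|\Pi_x(u)-\Pi_x(v)\|_1\le2\Lambda\ell_{uv}/2^x,\qquad\|\Pi_x(v)-\Pi_{x'}(v)\|_1\le2|x-x'| .$$
For $j\ge1$, let the new level-$j$ vector of $v$ be $\Pi_{x_v}(v)$, where $x_v=j+\log_2p(v)$. Property (H1) is immediate.

For (H2), take an edge with $0<p(u)\le p(v)$. Its new length is $\ell'=\ell_{uv}/p(u)$, and
$$x_v-x_u\le\log_2(1+\Lambda\ell'/r)\le1.5\,\Lambda\ell'/r .$$
So the two new vectors differ by at most $2\Lambda\ell'/2^j+3\Lambda\ell'/r\le5\Lambda\ell'/2^j$.

For (H3), suppose $u$ and $v$ share a new cluster. It comes from a level below $x_u+1$, so $G$ has a $u$–$v$ path of length at most $2\kappa2^jp(u)$. Along this path,
$$p\ge p(u)-2\kappa\Lambda2^jp(u)/r\ge p(u)/2 .$$
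The path therefore lies in $G_p$ and has length at most $4\kappa2^j$ there. ∎

**Proposition 6.** Let $G$ have lengths at least $1$ and undergo edge deletions. One can maintain $O(L)$ levels of an $(O(L),O(L^2),O(L^3))$-hierarchy in total time $\tilde O(m)$, with each vector $\pi_i(v)$ changing $O(L^2)$ times. The algorithm may abort. The probability of this can be made $m^{-c'}$ for any constant $c'$, even against an adaptive adversary that sees the hierarchy.

### The algorithm

For a large integer constant $c$, set
$$\Delta=\lfloor\log_{10/9}n\rfloor+1,\qquad k=T=2cL,\qquad\Lambda=4k\Delta,$$
$$\theta=6\Delta,\qquad Q=k\theta+3,\qquad\kappa=2(L+2)Q .$$
Initially and after each deletion, process the levels in increasing order. We describe level $i\ge1$, with $r=2^i$. It starts as one cluster $C$ with $\pi_C\equiv1$.

Write $G_C$ for $G_{\pi_C}$. The function $\pi_C$ will only decrease, so $G_C$ undergoes only deletions and length increases.

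**Monitors.** When a cluster $C$ is created, let $N$ be its number of vertices, and put $J=\lceil\log_2N\rceil$. For each $j=0,\dots,J$ and $t=1,\dots,T$, draw a list $S_{j,t}$ of $\sigma_j=2^{J-j}$ independent uniform vertices of $C$.

For each list, run Proposition 4 on $G_C$ with that list as the source set, $R=\kappa r/2$ and $\delta R=r/(4\kappa\Lambda)$. Lemma 5 supplies the required hierarchy. We call this instance a *monitor*. Its estimate $y_{j,t}(v)$ is within $r$ of
$$\min\{R,\ \mathrm{dist}_{G_C}(S_{j,t}\cap C,\,v)\}.$$
Call $v\in C$ *$j$-far* if $y_{j,t}(v)>(j+1)Qr$ for at least $T/2$ values of $t$. All these thresholds are less than $R-r$.

**Carving.** While $C$ has a far vertex, take the least $j$ for which some vertex $v$ is $j$-far. Draw a fresh exponential random variable $X$ with mean $\theta$. For $u\in C$, let
$$\chi(u)=jQ+2+X-\mathrm{dist}_{G_C}(v,u)/r,\quad\text{clipped to }[0,1].$$
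Create a child cluster $C'$ on the same level with $\pi_{C'}=\chi\pi_C$, and replace $\pi_C$ by $(1-\chi)\pi_C$. This removes $v$ from $C$. New clusters are processed in the same way.

The carve *touches* $u$ if $\chi(u)>0$, and it *splits* $u$ if $0<\chi(u)<1$. Abort instead of performing the carve if any of the following holds:

- **(a)** $X>Q-3$;
- **(b)** some vertex would be split for the $k$-th time on this level;
- **(c)** $C'$ would have more than $0.9N$ vertices, where $N$ is the initial size of $C$.

### Correctness and running time

**(H1).** By (c), each level has at most $\Delta$ generations of clusters. Give $u$ one token in each cluster that contains it. A split creates a token, and any other touch moves a token down one generation. By (b), $u$ has at most $k$ tokens. It is therefore touched at most $k\Delta$ times on the level, counting a final aborted carve, and it ever belongs to at most $k\Delta$ clusters of the level.

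**(H2).** Consider an edge $uv$ and a carve of $C$, with $a=\pi_C(u)\le b=\pi_C(v)$. If $a=0$, then $\|\pi_i(u)-\pi_i(v)\|_1$ is unchanged. Otherwise the contribution $b-a$ is replaced by
$$|a\chi(u)-b\chi(v)|+|a(1-\chi(u))-b(1-\chi(v))|\le(b-a)+2a|\chi(u)-\chi(v)| .$$
The edge has length $\ell_{uv}/a$ in $G_C$, so the increase is at most $2\ell_{uv}/r$. At most $2k\Delta$ carves touch $u$ or $v$. Hence (H2) holds at every moment. In particular, Lemma 5 always applies once the lower levels have been processed.

**(H3).** When processing ends, no vertex of $C$ is $J$-far. Each list $S_{J,t}$ is a single vertex, and every vertex of $C$ is within $R$ of $S_{J,t}$ in $G_C$ for more than half of the indices $t$. Any two vertices share such an index. They are therefore within $2R=\kappa r$ in $G_C$, and so also in $G$.

**Time.** Let $M_C=\sum_{v\in C}(1+\deg v)$ at the creation of $C$. Each $\pi_C(v)$ and each lower-level vector at $v$ changes $\tilde O(1)$ times. So each monitor of $C$ receives $\tilde O(M_C)$ changes. It has $1/\delta=\tilde O(1)$, and thus takes time $\tilde O(M_C)$.

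Each cluster has $\tilde O(1)$ monitors, and $\sum_CM_C=\tilde O(m)$ over all levels. Far vertices are tracked with counters, and clusters whose inputs have not changed are not visited. A carve is a Dijkstra search that scans only the touched vertices. The total time is $\tilde O(m)$.

### The probability of aborting

There are $\tilde O(n)$ clusters and carves in total.

**Rule (a)** applies to a given carve with probability $e^{-k}$.

**Rule (b).** For some number $x$ determined before $X$ is drawn, a carve touches $u$ exactly when $X>x$, and splits $u$ exactly when $x<X<x+1$. By memorylessness, each touch is a split with probability at most $1/\theta$, given the past. So $k$ splits occur among the at most $k\Delta$ touches of $u$ with probability at most
$$\binom{k\Delta}{k}\theta^{-k}\le2^{-k}.$$

**Rule (c).** Think of the algorithm as asking the monitors of $C$ to name a $j$-far vertex, for $j=0,1,\dots$, until it gets a positive answer. For each $j$, it asks at most $m+1+n\le3m$ questions.

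*Claim.* At most $4\sigma_j$ of the answers for index $j$ are positive.

For $j=0$, the answers name distinct vertices, and $N\le\sigma_0$. For $j\ge1$, the named vertex $v$ is not $(j-1)$-far. So more than $T/2$ of the lists $S_{j-1,t}$ have an entry in $C$ within $(jQ+1)r$ of $v$ in $G_C$. These entries have $\chi=1$, so they leave $C$ unless the algorithm aborts. Different answers thus account for disjoint sets of entries. There are $T\sigma_{j-1}=2T\sigma_j$ entries in all, which proves the claim.

Now fix a cluster $C$, by its position in the order of creation, and an index $j$. Give every random choice of the algorithm and the adversary its own random tape. Condition on all tapes except the one that generates the lists $S_{j,1},\dots,S_{j,T}$ of $C$. This determines the initial vertex set of $C$.

These lists affect the rest of the execution only through the answers for index $j$. Define the *transcript* to be the sequence of pairs (question number, named vertex) for the positive answers so far. The transcript determines $G_C$ and $v$ at the time of its last answer. Hence it determines the ball
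$$B=\{u\in C:\mathrm{dist}_{G_C}(v,u)\le((j+1)Q-1)r\}.$$
By the claim, there are at most $(3mn+1)^{4\sigma_j}\le(2m)^{8\sigma_j}$ transcripts. So $B$ belongs to a family of at most that many sets, and this family does not depend on the lists.

Suppose (c) applies to a carve with index $j$ and (a) does not. Then $C'\subseteq B$, so $|B|>0.9N$. Since $v$ is $j$-far, at least $T/2$ of the lists miss $B$ entirely. For a fixed set of this size, that has probability at most
$$2^T\,10^{-\sigma_jT/2}\le0.4^{\sigma_jT/2}.$$
A union bound over the family gives $\big((2m)^8\,0.4^{T/2}\big)^{\sigma_j}$.

Taking $c$ large and summing over all vertices, levels, clusters and indices proves Proposition 6. ∎

### Proofs of Theorems 2 and 3

Propositions 4 and 6 together solve the bounded problem in time $\tilde O(m/\delta^3)$. The outputs are determined by the updates and the hierarchy, so they give the adversary no further information. After an abort, restart on the current graph with fresh randomness. With Section 2, this proves Theorem 2.

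For Theorem 3, maintain a hierarchy on each graph $G_D$ of Section 2, with $\varepsilon=1$. Use levels up to the first $i$ with $2^i\ge\Lambda nR$. By (H2), any two connected vertices share a cluster on the top level.

Given $v\ne v'$, find the lowest level $i$ on which they share a cluster. Return $\kappa2^i$, or $\infty$ if there is no such level. By (H3), this is an upper bound on their distance in $G_D$. Their vectors on level $i-1$ have disjoint supports, so (H2) gives $2^i\le\Lambda\,\mathrm{dist}_{G_D}(v,v')$. The stretch in $G_D$ is therefore at most $\kappa\Lambda=O(L^5)$.

Rescaling to the original units and taking the minimum over $D$ loses at most another factor $2$. ∎

## 5. Insertions

Orient the edges arbitrarily. For a vector $g$ indexed by edges and a walk $Z$, let $g(Z)$ be the signed sum of $g$ along $Z$, and let $\ell(Z)$ be the length of $Z$.

A *frame* for $G$ is a multigraph $\hat G\supseteq G$, with loops allowed, together with a list of closed walks called *cells*. We require $\hat G$ to have the same vertices and distances as $G$. Call $g$ *flat* if $|g(Z)|\le\ell(Z)$ for every cell $Z$. The frame has *quality* $\alpha$ if every flat $g$ admits a vector $y$ with
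$$|g_e-(y_v-y_u)|\le\alpha\,\ell_e\qquad\text{for every edge }e=(u,v)\text{ of }\hat G. \tag{2}$$

**Proposition 7.** Let $G$ undergo insertions of edges with lengths in $[1,R]$, where $R\le m^{O(1)}$. One can deterministically maintain a frame of quality $\tilde O(1)$ in total time $\tilde O(m)$, only ever adding edges and cells. Each cell consists of at most three edges, all distinct, and each edge lies in at most four cells.

### Proof of Theorem 1 from Proposition 7

We solve the bounded problem. First insert an edge $\rho_v=(s,v)$ of length $R$ for every $v\ne s$. The distance from $s$ is now the truncated distance $d(v)$ that we want. Maintain a frame of quality $\alpha$ for this graph.

Let $b_v$ be the current degree of $v$ in $\hat G$, and let $M=\tilde O(m)$ be a fixed bound on $\sum_vb_v$. Put
$$\eta=\delta/3,\qquad\tau=\eta/\alpha,\qquad\mu=\eta R/\ln(2M),\qquad\theta=\mu/4 .$$

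We maintain a signed flow $f$ on $\hat G$ with net inflow $b_v$ at each $v\ne s$. A new edge gets flow $0$, and for each of its ends $v\neq s$ we add one unit of flow to $\rho_v$. Define
$$g_e(x)=\ell_e\cdot\mathrm{clip}_{[-1,1]}(x\ell_e/\theta),\qquad\Psi(f)=\sum_e\int_0^{f_e}g_e(x)\,dx\ \ge0,$$
and write $g_e$ for $g_e(f_e)$.

While some cell $Z$ has $|g(Z)|>\tau\ell(Z)$, push $\tau\theta/\ell(Z)$ units around it, in the direction in which $g(Z)$ is negative. The estimate for $v$ is $g_{\rho_v}$.

**Time.** Each new edge raises $\Psi$ by at most $2R$. The function $g_e(\cdot)$ is $(\ell_e^2/\theta)$-Lipschitz, so each push lowers $\Psi$ by at least
$$\tau^2\theta-\Big(\frac{\tau\theta}{\ell(Z)}\Big)^2\sum_{e\in Z}\frac{\ell_e^2}{2\theta}\ge\frac{\tau^2\theta}2 .$$
A push affects $O(1)$ cells and takes $O(1)$ time. The total is $O(MR/(\tau^2\theta))=\tilde O(m/\delta^3)$.

**Correctness.** When no push applies, $g/\tau$ is flat. So there is a vector $y$ with $y_s=0$ and $|g_e-(y_v-y_u)|\le\eta\ell_e$ on every edge. Since $|g_e|\le\ell_e$, we have $y_v\le(1+\eta)d(v)$.

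For the lower bound, put $z=(1-\eta)d-y$ and $\xi=e^{z/\mu}$. Then $\xi_s=1$, and $|z_u-z_v|\le2\ell_e$ on every edge. Reorient the edges so that $f\ge0$. Flow conservation gives
$$\sum_vb_v(\xi_v-1)=\sum_{e=(u,v)}f_e(\xi_v-\xi_u).$$
There are two kinds of terms on the right.

- If $f_e\ge\theta/\ell_e$, then $g_e=\ell_e$, so $z_v\le z_u$. The term is at most $0$.
- Otherwise, use $\xi_v-\xi_u\le\xi_v(z_v-z_u)/\mu\le2\ell_e\xi_v/\mu$. The term is at most $\xi_v/2$.

Hence $\sum_vb_v\xi_v\le2M$, so $z_v\le\eta R$ for every $v$. This gives $|y_v-d(v)|\le2\eta R$. Finally $|g_{\rho_v}-y_v|\le\eta R$, so the estimate is within $\delta R$ of $d(v)$. ∎

### Proof of Proposition 7

We first build a frame with no limits on the size or overlap of cells.

A *shortcut* of a walk $P$ is a new edge $e$ joining its ends, with $\ell_e\ge\ell(P)$. It comes with the cell formed by $P$ and the reverse of $e$. Shortcuts preserve distances, and a flat $g$ satisfies
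$$|g_e-g(P)|\le2\ell_e. \tag{3}$$
Every edge we add is a shortcut.

We maintain subgraphs $H_0,\dots,H_I$ of $\hat G$ whose edge lengths are powers of two. Each edge of $G$ is *offered* to $H_0$ as a shortcut, with its length rounded up to a power of two.

A graph keeps an offered edge unless it is a loop or has the same ends and length as an edge already kept. In those cases we add the loop or the two-edge cycle as a cell. So a closed walk of offered edges can be replaced by one of kept edges that is no longer. For flat $g$, this changes its $g$-value by at most twice its length.

**Building $H'=H_{i+1}$ from $H=H_i$.** The parameters $\beta\ge2$ and $J=O(L)$ are chosen below. For $v\in V(H)$ and $0\le j\le J$, define:

- $B_j(v)$, the ball of radius $2^j$ around $v$ in $H$;
- $K_j(v)$, the subgraph formed by all walks from $v$ of length at most $2^j$.

The pair $(v,j)$ is *sparse* if $|B_j(v)|<\beta$, and *dense* otherwise. A dense pair stays dense. We apply four rules.

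1. *Local cells.* Whenever $K_j(v)$ changes and $(v,j)$ is still sparse, compute shortest paths $P_{ac}$ in $K_j(v)$ between all pairs of its vertices. For all $a,c$ and each edge $e=xx'$ of $K_j(v)$, in both directions, add the cell $P_{ax}\,e\,P_{x'c}\,P_{ac}^{-1}$. For each new vertex $x$ of the ball, add a *ball edge*, which is a shortcut of $P_{vx}$ of length $2^j$.

2. *Pivots.* When $(v,j)$ becomes dense, pick $\beta$ vertices of $B_j(v)$. If one of them was already claimed at scale $j$ by a vertex $p$, set $p_j(v)=p$. Otherwise $v$ claims all of them at scale $j$, joins $H'$, and sets $p_j(v)=v$. In both cases add a *pivot edge*, which is a shortcut from $v$ to $p_j(v)$ of length $2^{j+1}$.

3. *Links.* When $(v,j)$ becomes dense and $j<J$, offer to $H'$ a shortcut of $p_j(v)\to v\to p_{j+1}(v)$ of length $2^{j+3}$.

4. *Projections.* Let $uv$ be an edge of $H$ or a ball edge, of length $2^j$ with $j+2\le J$. It is *ripe* once $(u,j+2)$ and $(v,j+2)$ are both dense. At that time, offer to $H'$ a shortcut of $p_{j+2}(u)\to u\to v\to p_{j+2}(v)$ of length $2^{j+5}$.

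Pivots never change, and each edge is projected at most once.

**Size and time.** Keep adjacency lists sorted by length. Since $H$ has no duplicate edges, a search from $v$ that scans only $K_j(v)$ and stops on seeing $\beta$ vertices takes time $\tilde O(\beta^2)$. We store its paths for use in rule 2.

Each vertex $x$ stores the sparse pairs $(v,j)$ with $x\in B_j(v)$, sorted by $2^j-\mathrm{dist}_H(v,x)$. A new edge changes $K_j(v)$ exactly when this key, at one of its ends, is at least its length. So the affected pairs are found in $\tilde O(1)$ time each.

A sparse $K_j(v)$ changes $\tilde O(\beta^2)$ times. Each change adds $\tilde O(\beta^4)$ cells with $O(\beta)$ edges each. If $|V(H_i)|\le n_i$, the level therefore costs $\tilde O(n_i\beta^7)$, plus $\tilde O(1)$ per offered edge. The claimed sets at each scale are disjoint, so $|V(H_{i+1})|\le(J+1)n_i/\beta$.

Take $n_0=n$, and on level $i$ use
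$$\beta=\big\lceil2(J+1)(n/n_i)^{1/7}\big\rceil,\qquad n/n_{i+1}=2\,(n/n_i)^{8/7}.$$
Then $H_I$ is empty for some $I=O(1+\log\log m)$ that does not depend on $J$. Also $n_i\beta^7=\tilde O(n)$, and each level offers at most $\tilde O(n)$ more edges than it was offered. The total size and time are $\tilde O(m)$. Choose $J=O(L)$ with $2^{J-3}\ge2\cdot288^I\,nR$.

**Quality.** Fix a flat $g$. Suppose $(v,j)$ is sparse and $P$ is a nonempty walk from $a$ to $c$ in $K_j(v)$. Then
$$|g(P)-g(P_{ac})|\le2\ell(P)\big(1+\log_2\ell(P)\big). \tag{4}$$
To see this, write $P=P_1\,e\,P_2$, where $P_1$ and $P_2$ each have length at most $\ell(P)/2$. The cell for $a,e,c$ has length at most $2\ell(P)$. Apply induction to $P_1$ and $P_2$.

*Claim.* For every closed walk $Z$ in $H$ with $\ell(Z)\le2^{J-3}$, there is a possibly empty closed walk $Z'$ in $H'$ with
$$\ell(Z')\le288\,\ell(Z),\qquad|g(Z)-g(Z')|=O(L)\,\ell(Z).$$

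*Proof.* Assume $Z$ is nonempty, and let $j^*=\lceil\log_2\ell(Z)\rceil$. If $(a,j^*)$ is sparse for some vertex $a$ of $Z$, then $Z$ lies in $K_{j^*}(a)$. By (4), the empty walk works.

Otherwise, traverse $Z$ in rounds. At the current vertex $a$, let $j<j^*$ be the largest index with $(a,j)$ sparse, or $j=-1$ if there is none. Take the longest prefix $P$ of the remaining walk with $\ell(P)\le2^j$, and let $x$ be its end.

Replace $P$ by the ball edge $ax$ of length $2^j$, or by nothing if $x=a$. By (3) and (4), this changes the $g$-value by $O(L2^j)$. The ball edge is ripe, because $B_{j+2}(a)$ and $B_{j+2}(x)$ both contain $B_{j+1}(a)$.

If the walk continues, let $e$ be its next edge.

- If $\ell_e\ge2^j$, keep $e$ and start the next round after it. The edge $e$ is ripe, because the ball of radius $4\ell_e$ around either end contains $B_{j+1}(a)$.
- Otherwise $\ell_e\le2^{j-1}$, so $\ell(P)>2^{j-1}$. Start the next round at $x$.

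In both cases the round consumes length at least $2^{j-1}$ and outputs at most twice what it consumes. A final round with no next edge outputs at most $2^j<\ell(Z)$. We obtain a closed walk $Z_1$ of ripe edges with $\ell(Z_1)\le3\ell(Z)$ and $|g(Z)-g(Z_1)|=O(L)\ell(Z)$.

Now replace each edge of $Z_1$ by its projection. Where consecutive edges of lengths $2^j$ and $2^{j'}$ meet at $v$, join $p_{j+2}(v)$ to $p_{j'+2}(v)$ by links. These links have total length at most $2^{\max(j,j')+5}$.

The result is a closed walk of offered edges, of length at most $(32+64)\,\ell(Z_1)\le288\,\ell(Z)$. When its shortcuts are expanded, the pivot edges cancel and $Z_1$ remains. By (3), its $g$-value is within $O(\ell(Z))$ of $g(Z_1)$. Passing to kept edges proves the claim. ∎

Iterating the claim until the empty graph $H_I$ shows that every simple cycle $Z$ of $G$ has
$$|g(Z)|\le\alpha_0\,\ell(Z),\qquad\alpha_0=O(L\cdot288^I)=\tilde O(1).$$
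Give each edge of $G$ weight $\alpha_0\ell_e+g_e$ forward and $\alpha_0\ell_e-g_e$ backward. There is no negative cycle, so a feasible potential $y$ exists. It satisfies (2) on $G$ with constant $\alpha_0$. Shortcuts are nested to depth $O(I)$, so (3) extends (2) to all of $\hat G$ with constant $\alpha_0+O(I)$.

**Bounding cell size and overlap.** Apply two transformations as the cells are created.

First, build a balanced binary tree over the edges of each cell. At every internal node, add a shortcut of the two child edges, with length equal to the sum of their lengths. The root is a loop, which we declare a cell. Discard the original cell. All cells now have at most three edges.

Second, replace the $t$-th occurrence of an edge $e$ in these cells by a new parallel copy $e_t$. Add a two-edge cell joining $e_t$ to $e_{\lfloor t/2\rfloor}$, where $e_0=e$. Each edge now lies in at most four cells, and no cell repeats an edge.

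Each transformation increases the size by a constant factor and uses trees of depth $O(L)$. If $g$ is flat after a transformation, summing along these trees shows that $g/O(L)$ was flat before it. The new edges are shortcuts nested to depth $O(L)$, so (3) extends (2) to them. Each transformation thus loses a factor $O(L)$ in quality. This proves Proposition 7. ∎
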